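\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}

\title{Linear and nonlinear waves on a Gross--Pitaevskii vortex line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the waves carried by the straight vortex line of degree one in the three-dimensional Gross--Pitaevskii equation. For all angular and axial wave numbers, we count the linear modes bound to the core and exclude eigenvalues from the interior of the essential spectrum. Pitaevskii's logarithmic law for long Kelvin waves is proved, together with its constant. We then construct helical travelling waves of every pitch $2\pi/k$, for all frequencies between $k^2$ and the linear Kelvin frequency.
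\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The equation and its vortex line}
In cylindrical coordinates $(r,\theta,z)$ on $\R^3$, the Gross--Pitaevskii equation
\begin{equation}\label{GP}\tag{GP}
i\partial_t\psi+\Delta\psi+(1-|\psi|^2)\psi=0
\end{equation}
has the stationary solution $V=\rho(r)e^{i\theta}$, where $\rho$ is the increasing solution of
\begin{equation}\label{profile}
\rho''+\frac{\rho'}r-\frac{\rho}{r^2}+(1-\rho^2)\rho=0,\qquad \rho(0)=0,\quad\rho(\infty)=1 .
\end{equation}
This is the basic model of a quantized vortex line in a superfluid. We want to know which waves can travel along it.

\subsection{The linearized problem}
Let $m\in\mathbb Z$, $k>0$ and $s=m\theta+kz-\omega t$. The function $e^{i\theta}(\rho+u(r)e^{is}-\overline{v(r)}e^{-is})$ solves \eqref{GP} to first order in $U=(u,v)^\top$ if $\mathcal H_{m,k}U=\omega U$, where
\[
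\mathcal H_{m,k}=\sigma_3(L_m+k^2),\qquad
L_m=\begin{pmatrix}D_{m+1}+2\rho^2-1&-\rho^2\\-\rho^2&D_{m-1}+2\rho^2-1\end{pmatrix},
\]
$\sigma_3=\operatorname{diag}(1,-1)$ and $D_j=-\partial_r^2-r^{-1}\partial_r+j^2r^{-2}$. Exchanging $u$ and $v$ turns $(m,\omega)$ into $(-m,-\omega)$, so it is enough to describe positive frequencies. Sound waves have frequencies above the Bogoliubov threshold
\[
\omega_B(k)=k\sqrt{k^2+2}.
\]
The eigenvalues in $(0,\omega_B(k))$ are the \emph{bound modes}. We write $N_m(k)$ for their number and $\omega_{m,0}(k)\le\omega_{m,1}(k)\le\dots$ for their values. The bottom of the positive spectrum is denoted by $\omega_m(k)$.

Three features make the problem delicate.
\begin{itemize}
\item One channel is open and one is closed at infinity, so that scalar results on embedded eigenvalues do not apply.
\item The frequency seen by the rotating fluid, $\omega-2m/r^2$, changes sign when $m>0$.
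\item The potential has an inverse square tail, whose effective sign depends on $k$.
\end{itemize}

\subsection{Earlier work on linear waves}
Pitaevskii \cite{Pit} derived formally the law $\omega\approx k^2\log(1/k)$ for the bending mode $m=-1$, called the \emph{Kelvin wave}. Asymptotic and numerical studies followed, in particular \cite{Row,Rob}; the formal value of the constant in this law can be found in \cite{Rob}. The status of the \emph{varicose} ($m=0$) and \emph{fluting} ($m=-2$) waves has been debated in the physics literature, and we refer to Papoutsis, Apfel and Navon \cite{PAN} for an account. These authors compute the three families numerically. By a formal large $r$ approximation, they predict a geometric sequence of bound modes whenever
\begin{equation}\label{alpha}
\alpha_m(k)^2:=1-m^2-\frac{1+2m\,\omega_B(k)}{1+k^2}
\end{equation}
is positive. This approximation does not decide what happens otherwise.

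The rigorous results known to us concern $k=0$. The nonnegativity of $L_m$ is proved in \cite{Mir95,DFK}. For $m=k=0$, the spectral resolution is constructed in \cite{CGP,LSS}, and embedded eigenvalues are excluded by Collot, Germain and Pacherie \cite{CGP}.

\subsection{Earlier work on nonlinear waves}
Chiron \cite{Chi} constructed travelling waves of \eqref{GP} with one helical vortex, and D\'avila, del Pino, Medina and Rodiac \cite{DPMR} obtained solutions with several helices. Both works treat a singular limit, where the speed is small and the pitch is much larger than the core. We are not aware of a construction for arbitrary pitch.

\subsection{Main results}

\subsubsection{The spectrum} Define $k_1,k_2>0$ by
\[
k_1^2=\frac{\sqrt5}2-1,\qquad k_2^2=\frac{8\sqrt2-4}7 .
\]

\begin{thm}[Spectrum of the vortex line]\label{thmspec}
Let $m\in\mathbb Z$ and $k>0$.
\begin{itemize}
\item[(i)] \emph{Structure.} The spectrum of $\mathcal H_{m,k}$ is real, and its essential part is $\{|\omega|\ge\omega_B(k)\}$. There is no eigenvalue with $|\omega|>\omega_B(k)$. The eigenvalues with $|\omega|<\omega_B(k)$ are algebraically simple.
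\item[(ii)] \emph{Selection rule.} If $m\notin\{0,-1,-2\}$, then $N_m(k)=0$.
\item[(iii)] \emph{Varicose waves.} $N_0(k)=\infty$.
\item[(iv)] \emph{Kelvin waves.} $N_{-1}(k)=1$ if $k\le k_1$, and $N_{-1}(k)=\infty$ if $k>k_1$.
\item[(v)] \emph{Fluting waves.} There is $k_*\in[7/\sqrt{156},k_2)$ such that
\[
N_{-2}(k)=\begin{cases}0&\text{if }k\le k_*,\\ 1&\text{if }k_*<k\le k_2,\\ \infty&\text{if }k>k_2.\end{cases}
\]
\end{itemize}
\end{thm}

\begin{rem}\leavevmode
\begin{itemize}
\item The numbers $k_1$ and $k_2$ are the zeros of $\alpha_{-1}^2$ and $\alpha_{-2}^2$. The criterion of \cite{PAN} for infinitely many modes is therefore necessary and sufficient.
\item It is suggested in \cite{PAN} that the core is too shallow to hold a fluting mode when $\alpha_{-2}^2<0$. This is correct for $k\le k_*$, but not in the nonempty interval $(k_*,k_2)$.
\item We have no closed formula for $k_*$, and we make no claim about eigenvalues located exactly at $\pm\omega_B(k)$.
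\end{itemize}
\end{rem}

\subsubsection{The dispersion relations} Let $\gamma$ be Euler's constant and
\[
c_0=\lim_{R\to\infty}\Big[\int_0^R\Big(\rho'^2+\frac{\rho^2}{r^2}\Big)r\dd r-\log R\Big].
\]
For $m\in\{0,-1,-2\}$, let $E_{m,0}<E_{m,1}<\dots<0$ be the negative eigenvalues of the scalar operator $D_{m+1}-2(1-\rho^2)$.

\begin{thm}[Dispersion relations]\label{thmdisp}
Each $\omega_{m,n}$ is real analytic on the open half-line where it is defined, and $\omega_{m,n}'(k)>2k$. Moreover:
\begin{itemize}
\item[(i)] \emph{Pitaevskii's law.} As $k\to0$,
\[
\omega_{-1,0}(k)=k^2\Big(\log\frac2k-\gamma+c_0\Big)+O(k^3|\log k|).
\]
\item[(ii)] \emph{Short waves.} $0\le k^2+1+E_{m,n}-\omega_{m,n}(k)\le 1/(2k^2)$.
\item[(iii)] \emph{Geometric accumulation.} If $\alpha_m(k)^2>0$, there is $C=C(m,k)$ such that, for all $n$,
\[
C^{-1}e^{-2\pi n/\alpha_m(k)}\le\omega_B(k)-\omega_{m,n}(k)\le Ce^{-2\pi n/\alpha_m(k)}.
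\]
\end{itemize}
\end{thm}

\subsubsection{Travelling waves}
A \emph{wave of type} $(m,k,\omega)$ is a solution of \eqref{GP} of the form
\[
\psi=e^{i\theta}W(r,m\theta+kz-\omega t),\qquad \psi(0)-V\in H^1\big(\R^2\times\R/\tfrac{2\pi}k\mathbb Z\big),
\]
with $W$ being $2\pi$-periodic in its second variable. It travels along the axis at speed $\omega/k$. By elliptic regularity it is smooth, and $\psi-V\to0$ uniformly as $r\to\infty$. We set
\[
\omega_m^*(k)=\inf_{n\ge1}\ \omega_{nm}(nk)/n .
\]

\begin{thm}[Travelling waves of every pitch]\label{thmnl}
Let $m\in\mathbb Z$ and $k>0$. Then $\omega_m^*(k)>k^2$, and $\omega_m^*(k)=\omega_m(k)$ if $m\ne0$.
\begin{itemize}
\item[(i)] \emph{Existence.} For every $\omega\in(k^2,\omega_m^*(k))$, there is a wave of type $(m,k,\omega)$ with $\partial_z\psi\not\equiv0$.
\item[(ii)] \emph{Rigidity.} If $|m|\ne1$ and $|\omega|\le k^2$, the only wave of type $(m,k,\omega)$ is $V$.
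\item[(iii)] \emph{Nonlinear Kelvin waves.} A smooth curve $\psi_\varepsilon$ of waves of type $(-1,k,\omega(\varepsilon))$ bifurcates from $V$ at $\omega(0)=\omega_{-1,0}(k)$. For small $\varepsilon>0$, the zero set of $\psi_\varepsilon(t)$ is a single helix of pitch $2\pi/k$ and radius $\varepsilon+O(\varepsilon^2)$.
\end{itemize}
\end{thm}

\begin{rem}\leavevmode
\begin{itemize}
\item There is no small parameter in (i). For $m=-1$, it covers all speeds between $k$ and the phase velocity of the linear Kelvin wave.
\item For $k\ge\sqrt2$ these waves are supersonic. Nonconstant travelling waves of finite energy never are \cite{Gra}.
\item We do not describe the zero set of the solutions in (i), and we do not know whether (ii) holds for $|m|=1$.
\end{itemize}
\end{rem}

\subsection{Organization of the paper}

\textit{Section \ref{secnot}} fixes the notation.

\smallskip
\textit{Section \ref{secgen}} reduces the count of bound modes to the computation of a Morse index.

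\smallskip
\textit{Section \ref{secjost}} shows that the solution with the fastest decay at infinity is singular on the axis. This gives Theorem \ref{thmspec}(i).

\smallskip
\textit{Section \ref{seclong}} proves Pitaevskii's law by matching upper and lower bounds for a quadratic form.

\smallskip
\textit{Section \ref{seccount}} completes the proofs of Theorems \ref{thmspec} and \ref{thmdisp}. The index is monotone in $k$, so that upper bounds are needed at only three wave numbers.

\smallskip
\textit{Section \ref{secnl}} proves Theorem \ref{thmnl}. The spectral results provide a mountain pass geometry, and a scaling identity bounds the radius of the solutions.

\smallskip
\textit{Appendix \ref{app}} contains an explicit bound on $\rho$ and three polynomial inequalities, all of which can be checked by hand.

\section{Notations}\label{secnot}

\noindent\underline{Constants.} The letters $c,C$ stand for positive constants which may change from line to line.

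\step{Function spaces.} Unless otherwise stated, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(r\dd r)$. The operator $D_j$ is self-adjoint on $\{f: fe^{ij\theta}\in H^2(\R^2)\}$, which fixes the domain of $L_m$. The space $C_c^\infty(0,\infty)$ is a form core for $D_j$, also when $j=0$. Quadratic forms are evaluated on real functions. The \emph{index} of a form is the supremum of the dimensions of the subspaces on which it is negative definite.

\step{The profile.} We write
\[
q=1-\rho^2,\qquad x=r^2,\qquad h=xq,\qquad\xi=\log r,\qquad A_j=D_j-2q.
\]
Equation \eqref{profile} becomes $\rho_{\xi\xi}=(1-h)\rho$.

\step{The threshold parameter.} We set $\tau=1+k^2+\omega_B(k)$. It increases from $1$ to $\infty$ with $k$, and
\[
\tau^{-1}=1+k^2-\omega_B(k),\qquad k^2=\frac{(\tau-1)^2}{2\tau}.
\]
The wave numbers $k_1$, $k_2$ and $k_0:=7/\sqrt{156}$ correspond to
\[
\tau_1=\frac{1+\sqrt5}2,\qquad\tau_2=1+2\sqrt2,\qquad\tau_0=\frac{13}6 .
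\]

\section{Generalities}\label{secgen}

\begin{lem}[\cite{HH,CEQ}]
The function $\rho$ extends to a smooth odd function, and $\rho'>0$ on $[0,\infty)$. As $r\to\infty$, $h=1+O(r^{-2})$ and $\rho'=O(r^{-3})$.
\end{lem}

The next bound is proved in Appendix \ref{app}.

\begin{lem}[Explicit bound]\label{lembound}
With $y=x/(x+6)$, one has $0<h\le y(6-5y)\le9/5$. In particular, $A_j\ge0$ for $|j|\ge2$.
\end{lem}

We now change unknowns to $a=v-u$ and $b=v+u$, and set
\[
P=D_1-q+\frac{m^2}{r^2}+k^2,\qquad\Omega=\omega-\frac{2m}{r^2}.
\]
The equation $\mathcal H_{m,k}U=\omega U$ is equivalent to
\begin{equation}\label{sys}
(P+2\rho^2)a=-\Omega b,\qquad Pb=-\Omega a .
\end{equation}
Given positive functions $a_0,b_0$, let $\beta_1=(P+2\rho^2)a_0/a_0$ and $\beta_2=Pb_0/b_0$. We use two choices, which come from the phase and translation invariances. By \eqref{profile} and its derivative,
\begin{align}
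(a_0,b_0)&=(\rho,\rho):&\beta_1&=k^2+\frac{m^2}{r^2}+2\rho^2,&\beta_2&=k^2+\frac{m^2}{r^2};\label{pair0}\\
(a_0,b_0)&=\Big(\rho',\frac\rho r\Big):&\beta_1&=k^2+\frac{m^2-1}{r^2}+\frac{2b_0}{r^2a_0},&\beta_2&=k^2+\frac{m^2-1}{r^2}+\frac{2a_0}{r^2b_0}.\label{pair1}
\end{align}
For the second choice and $m\ne0$,
\begin{equation}\label{amgm}
\beta_1a^2+\beta_2b^2\ge\frac{2(m^2+1)}{r^2}|ab|\ge\frac{4|m|}{r^2}|ab| .
\end{equation}
For $U\in C_c^\infty(0,\infty)^2$, integration by parts gives the ground state representation
\begin{multline}\label{picone}
2\langle(L_m+k^2-\omega\sigma_3)U,U\rangle\\
=\int_0^\infty\Big[a_0^2\big|(a/a_0)'\big|^2+b_0^2\big|(b/b_0)'\big|^2+\beta_1a^2+\beta_2b^2+2\Omega ab\Big]r\dd r .
\end{multline}
Taking $k=\omega=0$, with \eqref{pair0} if $m=0$ and \eqref{pair1} otherwise, we recover the known inequality $L_m\ge0$ \cite{Mir95,DFK}.

\begin{lem}[Counting principle]\label{lemcount}
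The spectrum of $\mathcal H_{m,k}$ is real, its eigenvalues are semisimple, and its essential spectrum is $\{|\omega|\ge\omega_B(k)\}$. For $0<\omega\le\omega_B(k)$, the number of eigenvalues in $(0,\omega)$ is the index of $L_m+k^2-\omega\sigma_3$. For $\omega\ge0$, this operator is nonnegative if and only if $\omega\le\omega_m(k)$. Finally, $\omega_m(k)>k^2$.
\end{lem}

\begin{proof}
Let $B=L_m+k^2\ge k^2$. The bounded operators $\mathcal H_{m,k}^{-1}=B^{-1}\sigma_3$ and $K=B^{-1/2}\sigma_3B^{-1/2}$ have the same nonzero spectrum, with the same geometric and algebraic multiplicities, and $K$ is self-adjoint. This gives the first two claims.

For real $\omega$, the potential of $B-\omega\sigma_3$ converges at infinity to a matrix with eigenvalues $1+k^2\pm\sqrt{1+\omega^2}$. By Weyl's theorem, $\mathcal H_{m,k}-\omega=\sigma_3(B-\omega\sigma_3)$ is Fredholm exactly when $|\omega|<\omega_B(k)$, and by the analytic Fredholm theorem the spectrum is discrete in that interval. The statements on the index and on nonnegativity follow from the identity of forms $B-\omega\sigma_3=B^{1/2}(1-\omega K)B^{1/2}$.

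An eigenfunction with eigenvalue $\omega>0$ has $v\neq0$ and satisfies
\begin{equation}\label{krein}
\omega(\|u\|^2-\|v\|^2)=\langle BU,U\rangle\ge k^2\|U\|^2 .
\end{equation}
Hence $\omega>k^2$. Since also $\omega_B(k)>k^2$, the last claim follows.
\end{proof}

\section{The fast decaying Jost solution}\label{secjost}

Fix $\omega>0$ with $\omega\ne\omega_B(k)$. If $(a,b)$ solves \eqref{sys}, then $Y=\sqrt r\,(a,b)^\top$ solves
\[
Y''=\left[\begin{pmatrix}k^2+2&\omega\\\omega&k^2\end{pmatrix}+O(r^{-2})\right]Y\qquad(r\to\infty).
\]
The constant matrix has eigenvalues $\kappa_\pm^2=1+k^2\pm\sqrt{1+\omega^2}$, and $\kappa_+^2$ has an eigenvector with positive entries.

We use Levinson's theorem \cite[Chapter 3, Section 8]{CL}: an integrable perturbation of a first order constant system with distinct eigenvalues $\lambda_j$ and eigenvectors $e_j$ has a basis of solutions $e^{\lambda_jr}(e_j+o(1))$. It yields a real solution $J=(a,b)$ of \eqref{sys} which is $O(e^{-\kappa_+r})$ along with its derivative, and such that $a,b>0$ for large $r$. The solutions which are in $L^2(r\dd r)$ near infinity are the multiples of $J$ if $\omega>\omega_B(k)$. They form a plane containing $J$ if $\omega<\omega_B(k)$.

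\begin{prop}\label{propjost}
The solution $J$ does not belong to $C^1([0,\infty))^2$.
\end{prop}

The sign argument in Step 1 below is that of \cite[Section 9]{CGP}, where $m=k=0$. Step 2 deals with the region where $\Omega<0$.

\begin{proof}
If $m\le0$, we use the pair \eqref{pair0} and set $r_c=0$. If $m\ge1$, we use \eqref{pair1} and set $r_c=\sqrt{2m/\omega}$. In both cases $\beta_1,\beta_2>0$, and $\Omega>0$ on $(r_c,\infty)$. The functions
\[
f_1=ra_0^2(a/a_0)',\qquad f_2=rb_0^2(b/b_0)'
\]
tend to zero at infinity, and \eqref{sys} gives
\[
f_1'=ra_0(\beta_1a+\Omega b),\qquad f_2'=rb_0(\beta_2b+\Omega a).
\]

\step{Step 1: the region $r>r_c$.} Let $(r_1,\infty)$, with $r_1\ge r_c$, be the largest such interval on which $a,b>0$. There $f_1',f_2'>0$, hence $f_1,f_2<0$. Thus $a/a_0$ and $b/b_0$ are positive and decreasing, and neither can vanish at $r_1$. It follows that $r_1=r_c$.

If $m\le0$, then $f_1=r(\rho a'-\rho'a)$ is negative and increasing on $(0,\infty)$. It does not tend to zero at the origin, which proves the proposition in this case.

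\step{Step 2: the region $r<r_c$.} Let $m\ge1$ and $G=f_1a/a_0+f_2b/b_0$. By Step 1, $G(r_c)<0$. Moreover,
\[
G'=r\Big[a_0^2\big|(a/a_0)'\big|^2+b_0^2\big|(b/b_0)'\big|^2+\beta_1a^2+\beta_2b^2+2\Omega ab\Big].
\]
On $(0,r_c)$ we have $|\Omega|\le2m/r^2$, so that $G'\ge0$ by \eqref{amgm}. Therefore $G\le G(r_c)<0$ on $(0,r_c)$. But $a_0,b_0$ are smooth and positive up to $r=0$, so a $C^1$ solution would give $G(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmspec}(i)]
By Lemma \ref{lemcount} and the symmetry $(m,\omega)\mapsto(-m,-\omega)$, it remains to study the eigenspaces for $\omega>0$. For an eigenfunction, the pair $(ue^{i(m+1)\theta},ve^{i(m-1)\theta})$ solves an elliptic system on $\R^2$ with smooth coefficients, so $u,v\in C^1([0,\infty))$. By Proposition \ref{propjost}, $J$ is not an eigenfunction. The eigenspace is thus trivial if $\omega>\omega_B(k)$, and has dimension at most one if $\omega<\omega_B(k)$.
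\end{proof}

\section{Kelvin waves in the long wave limit $k\to0$}\label{seclong}

In this section $m=-1$ and $k$ is small. We prove that $N_{-1}(k)\ge1$ and that Theorem \ref{thmdisp}(i) holds. Set
\[
\lambda(k)=k^2\Big(\log\frac2k-\gamma+c_0\Big),\qquad\nu=r\rho'^2+\frac{\rho^2}r .
\]
The weight $\nu$ is comparable to $r/(1+r^2)$. Integrals below are over $(0,\infty)$, with respect to $\dd r$.

\step{Step 1: reduction to a scalar form.} In \eqref{picone}, we take the pair \eqref{pair1} and write $b=b_0G$, $a=-a_0G+e$. This gives
\begin{multline}\label{kelvinform}
2\langle(L_{-1}+k^2-\omega\sigma_3)U,U\rangle=\mathcal E_k(G)-\omega\int(\rho^2)'G^2\\
+\int r\Big[a_0^2\big|(a/a_0)'\big|^2+\Big(\frac{2\rho}{r^3\rho'}+k^2\Big)e^2+2(\omega b_0-k^2a_0)Ge\Big],
\end{multline}
where
\[
\mathcal E_k(G)=\int\frac{\rho^2}rG'^2+k^2\int\nu G^2 .
\]
Since $r^3\rho'\le C\rho$, the second line of \eqref{kelvinform} is at least $-C\omega^2\int\nu G^2$ when $\omega\ge k^2$.

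\step{Step 2: an identity for $\mathcal E_k$.} With $K_0,K_1$ the modified Bessel functions, let
\[
g=krK_1(kr),\qquad j=-\frac{g'}{rg}=\frac{kK_0(kr)}{rK_1(kr)} .
\]
Then $j'=rj^2-k^2/r$. The standard properties of $K_0,K_1$ give $0<g\le1$, $0<rj\le k$, $rj^2\le Ck^3$, and $j+k^2\log r\to k^2(\log(2/k)-\gamma)$ as $r\to0$. Hence $\Lambda:=j+k^2(\log r+c_0)$ satisfies
\begin{equation}\label{Lambda}
\lambda(k)\le\Lambda(r)\le\lambda(k)+Ck^3r .
\end{equation}
Next, define $\zeta(r)=\int_0^r\nu-\rho(r)^2(\log r+c_0)$. This function is $O(r^2|\log r|)$ at zero and $O(r^{-2}\log r)$ at infinity. Thus $\zeta$ is integrable and $|\zeta|+r\zeta^2/\rho^2\le C\nu$.

Put $\Gamma=G'+rjG$. We expand $\Gamma^2$, use $\nu=\rho^2/r+(\rho^2)'(\log r+c_0)+\zeta'$, and integrate by parts to find
\begin{equation}\label{calib}
\mathcal E_k(G)=\int\frac{\rho^2}r\Gamma^2+\int(\rho^2)'\Lambda G^2-2k^2\int\zeta G\Gamma+2k^2\int\zeta\,rj\,G^2 .
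\end{equation}

\step{Step 3: upper bound.} Take $G=g$ and $e=0$. The corresponding $U$ is in the form domain, and the boundary terms in \eqref{kelvinform} and \eqref{calib} vanish. We have $\Gamma=0$ and $g'^2\le Ck^3r$. Since $r(\rho^2)'$ and $r^2\rho'^2$ are integrable, \eqref{kelvinform} equals
\[
(\lambda(k)-\omega)\int(\rho^2)'g^2+O(k^3),
\]
with an error independent of $\omega$. The integral tends to $1$ as $k\to0$. The form is therefore negative for $\omega=\lambda(k)+Ck^3$, which is less than $\omega_B(k)$. By Lemma \ref{lemcount}, $N_{-1}(k)\ge1$ and $\omega_{-1,0}(k)\le\lambda(k)+Ck^3$.

\step{Step 4: lower bound.} Completing the square in $\Gamma$ in \eqref{calib} and using \eqref{Lambda}, we get for all small $\kappa>0$ and $G\in C_c^\infty(0,\infty)$
\[
\mathcal E_\kappa(G)\ge\lambda(\kappa)\int(\rho^2)'G^2-C\kappa^3\int\nu G^2 .
\]
Choose $\kappa^2=k^2-C_1k^3$ and $\omega=\lambda(\kappa)\ge k^2$. By Step 1, \eqref{kelvinform} is at least
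\[
(C_1k^3-C\kappa^3-C\omega^2)\int\nu G^2,
\]
which is nonnegative for $C_1$ large and $k$ small. Hence $\omega_{-1,0}(k)\ge\lambda(\kappa)=\lambda(k)+O(k^3|\log k|)$. \qed

\section{Counting the bound modes}\label{seccount}

\subsection{The threshold form}
By Lemma \ref{lemcount}, $N_m(k)$ is the index of the form $\mathcal Q_{m,\tau}$ of
\[
L_m+k^2-\omega_B(k)\sigma_3=\begin{pmatrix}A_{m+1}+\tau^{-1}&-\rho^2\\-\rho^2&A_{m-1}+\tau\end{pmatrix}.
\]
In the variable $\xi=\log r$, it reads $\mathcal Q_{m,\tau}(U)=\int_\R(|U_\xi|^2+MU\cdot U)\dd\xi$, with
\begin{equation}\label{M}
M=\begin{pmatrix}(m+1)^2-2h+x/\tau&h-x\\h-x&(m-1)^2-2h+\tau x\end{pmatrix}.
\end{equation}

\begin{lem}[Monotonicity]\label{lemmono}
If $|m+1|\ge2$, then $N_m(k)=0$ for all $k$. The functions $N_{-1}$ and $N_{-2}$ are nondecreasing.
\end{lem}

\begin{proof}
If $|m+1|\ge2$, then $A_{m+1}\ge0$ by Lemma \ref{lembound}. Minimizing over $u$ shows that $\mathcal Q_{m,\tau}$ has the same index as
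\[
S(\tau)=A_{m-1}+\tau-\rho^2(A_{m+1}+\tau^{-1})^{-1}\rho^2 .
\]
Now $S'(\tau)=1-\rho^2(\tau A_{m+1}+1)^{-2}\rho^2\ge0$, and $S(1)\ge0$ because $L_m\ge0$. Hence $S(\tau)\geq 0$ for $\tau\ge1$.

If $m\le-1$, then $A_{m-1}\ge0$ and we minimize over $v$ instead. The index is that of $A_{m+1}+\tau^{-1}-\rho^2(A_{m-1}+\tau)^{-1}\rho^2$. The derivative of this operator in $\tau$ is $-\tau^{-2}+\rho^2(A_{m-1}+\tau)^{-2}\rho^2\le0$.
\end{proof}

\subsection{Lower bounds on the index}
Set
\[
\mu=2(\tau+\tau^{-1}-1),\qquad p_m(\tau)=(m+1)^2\tau^2+(m-1)^2-\tau\mu .
\]
One checks that $p_m=-(1+\tau^2)\alpha_m(k)^2$, with $\alpha_m$ as in \eqref{alpha}, and that
\[
p_0=-(\tau-1)^2,\qquad p_{-1}=-2(\tau^2-\tau-1),\qquad p_{-2}=-(\tau^2-2\tau-7).
\]

\begin{lem}\label{lemlower}
$N_0(k)=\infty$ for all $k$, $N_{-1}(k)=\infty$ for $k>k_1$, and $N_{-2}(k)=\infty$ for $k>k_2$. Moreover, $N_{-2}(k_2)\ge1$.
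\end{lem}

\begin{proof}
The terms of \eqref{M} containing $x$ vanish on the vector $(\tau,1)$, so
\begin{equation}\label{test}
\mathcal Q_{m,\tau}(\tau v,v)=\int_\R\Big[(1+\tau^2)v_\xi^2+\big(p_m+\tau\mu(1-h)\big)v^2\Big]\dd\xi .
\end{equation}
In the first three cases $p_m<0$. Since $h\to1$ at infinity, disjoint and distant translates of a wide bump function span a negative subspace of infinite dimension.

For $m=-2$ and $\tau=\tau_2$, we have $p_m=0$ and $\tau\mu=\tau^2+9$. Take $v=\rho\,\chi(\xi/T)$, where $\chi\in C_c^\infty(\R)$ equals one near zero. The equation of $\rho$ gives $\int(1-h)\rho^2\dd\xi=-\int\rho_\xi^2\dd\xi$. As $T\to\infty$, \eqref{test} therefore converges to $-8\int\rho_\xi^2\dd\xi<0$.
\end{proof}

\subsection{Upper bounds on the index}
For $\beta>0$, let
\[
Z_\beta=\frac{8\beta x}{(x+\beta)^2}=2\operatorname{sech}^2\big(\xi-\tfrac12\log\beta\big).
\]
The operator $-\partial_\xi^2-Z_\beta$ on $L^2(\R)$ has exactly one negative eigenvalue, which is simple and equal to $-1$. The following lemma is proved in Appendix \ref{app}.

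\begin{lem}[Comparison]\label{lemcomp}
The matrix $M+\operatorname{diag}(Y,0)$ is nonnegative for all $r>0$ in each of these cases:
\begin{itemize}
\item[(a)] $m=-1$, $\tau=\tau_1$ and $Y=Z_{11/2}$;
\item[(b)] $m=-2$, $\tau=\tau_2$ and $Y=Z_{11/2}$;
\item[(c)] $m=-2$, $\tau=\tau_0$ and $Y=Z_5-1$.
\end{itemize}
\end{lem}

In these cases $\mathcal Q_{m,\tau}(U)\ge\int(u_\xi^2-Yu^2)\dd\xi$. Consequently,
\begin{equation}\label{upper}
N_{-1}(k_1)\le1,\qquad N_{-2}(k_2)\le1,\qquad N_{-2}(k_0)=0 .
\end{equation}

\subsection{End of the proof of Theorem \ref{thmspec}}
Assertion (ii) is in Lemma \ref{lemmono}, and (iii) is in Lemma \ref{lemlower}. Assertion (iv) follows from these two lemmas, \eqref{upper}, and the bound $N_{-1}(k)\ge1$ for small $k$ from Section \ref{seclong}.

The set $\{k>0:N_{-2}(k)=0\}$ is closed in $(0,\infty)$, since $\mathcal Q_{-2,\tau}(U)$ is continuous in $\tau$. It contains $k_0$ but not $k_2$. By monotonicity it equals $(0,k_*]$ for some $k_*\in[k_0,k_2)$. The rest of (v) follows from \eqref{upper} and Lemma \ref{lemlower}. \qed

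\subsection{End of the proof of Theorem \ref{thmdisp}}
The bound modes are isolated and simple, hence analytic in $k$. Differentiating $(L_m+k^2-\omega\sigma_3)U=0$ and pairing with $U$ gives, by \eqref{krein},
\[
\omega'(k)=2k\,\frac{\|u\|^2+\|v\|^2}{\|u\|^2-\|v\|^2}>2k .
\]

\step{Proof of (ii).} Let $\omega=\omega_{m,n}(k)$. Since $L_m\ge0$, we have $A_{m-1}+1\ge0$. Minimizing over $v$ and using Lemma \ref{lemcount}, we see that
\[
A_{m+1}+1+k^2-\omega-\rho^2(A_{m-1}+1+k^2+\omega)^{-1}\rho^2
\]
has index $n$ and a nontrivial kernel. Its min-max value number $n$, counted from zero, thus vanishes. As $\omega>k^2$, the subtracted operator lies between $0$ and $1/(2k^2)$. The min-max principle gives (ii).

\step{Proof of (iii).} Write $\alpha=\alpha_m(k)>0$. For small $\delta>0$, the number $n(\delta)$ of eigenvalues in $(0,\omega_B-\delta)$ is the index of $\mathcal Q_{m,\tau}$ with $M$ replaced by $M+\delta x\sigma_3$. Fix a large $R$. Imposing $U(R)=0$ lowers the index by at most two, and the interval $(0,R)$ contributes a bounded amount.

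For $r>R$, let $(f,g)$ be the coordinates of $U$ in an orthonormal basis whose first vector is parallel to $(\tau,1)$. By \eqref{M} and \eqref{test}, the potential term is
\[
\Big(-\alpha^2+O(x^{-1})+\frac{\tau^2-1}{\tau^2+1}\delta x\Big)f^2+O(1+\delta x)fg+\big((\tau+\tau^{-1})x+O(1+\delta x)\big)g^2 .
\]
The cross term is bounded by $xg^2+C(x^{-1}+\delta^2x)f^2$, and $\tau+\tau^{-1}>2$. Up to $O(1)$, $n(\delta)$ thus lies between the indices of the Dirichlet operators
\[
-\partial_\xi^2-\alpha^2\pm Ce^{-2\xi}+c_\pm\delta e^{2\xi}\quad\text{on }(\log R,\infty),\qquad c_\pm>0 .
\]
By Sturm's theorem, these indices count the zeros of the solutions at zero energy. For $\xi>\frac12|\log\delta|+C'$ the potential is positive, and there is at most one zero. On the remaining interval the potential differs from $-\alpha^2$ by a function bounded in $L^1$ uniformly in $\delta$. There the Pr\"ufer angle $\arg(f_\xi+i\alpha f)$ increases by $\frac\alpha2|\log\delta|+O(1)$. Hence $n(\delta)=\frac\alpha{2\pi}|\log\delta|+O(1)$. Taking $\delta=\omega_B-\omega_{m,n}$, for which $n(\delta)=n$, gives (iii). \qed

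\section{Travelling waves}\label{secnl}

\subsection{Higher harmonics}

\begin{lem}[Nonresonance]\label{lemharm}
One has $\omega_m^*(k)>k^2$. If $m\ne0$, then
\[
\inf_{n\ge2}\ \omega_{nm}(nk)/n>\omega_B(k),
\]
and in particular $\omega_m^*(k)=\omega_m(k)$.
\end{lem}

\begin{proof}
By Lemma \ref{lemcount}, $\omega_{nm}(nk)/n>nk^2$. This gives the first claim and shows that the infima are attained. Let $m\ne0$ and $n\ge2$. If $N_{nm}(nk)=0$, then $\omega_{nm}(nk)=\omega_B(nk)>n\omega_B(k)$. By Theorem \ref{thmspec}, this leaves only the case $nm=-2$, $n=2$, $2k>k_0$.

In that case, we add $(4k^2-k_0^2)(1-\sigma_3)\ge0$ to $L_{-2}+k_0^2-\omega_B(k_0)\sigma_3\ge0$ and obtain
\[
\omega_{-2}(2k)-4k^2\ge\omega_B(k_0)-k_0^2=1-\tau_0^{-1}=\tfrac7{13}.
\]
On the other hand, $2\omega_B(k)-4k^2=4-\tau-3/\tau\le4-2\sqrt3<\frac7{13}$.
\end{proof}

\subsection{Rigidity}
With $\mathsf N=-i\partial_s$, the equation for $W(r,s)=\sum_nW_n(r)e^{ins}$ is
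\begin{equation}\label{eqW}
\Big(D_0+\frac{(m\mathsf N+1)^2}{r^2}+k^2\mathsf N^2-\omega\mathsf N\Big)W=(1-|W|^2)W .
\end{equation}
We write $[\,\cdot\,]$ for the average in $s$. The next proof combines division by $\rho$ with a Pohozaev identity, a device due to Mironescu \cite{Mir96}.

\begin{lem}\label{lemrigid}
Consider a wave of type $(m,k,\omega)$ such that $nm\ne-1$ and $k^2n^2\ge\omega n$ whenever $W_n\not\equiv0$. Then $W=\rho$.
\end{lem}

\begin{proof}
The function $w=W/\rho$ solves
\[
\frac1r(r\rho^2w_r)_r=\rho^2\Big(\frac{m\mathsf N(m\mathsf N+2)}{r^2}+k^2\mathsf N^2-\omega\mathsf N\Big)w-\rho^4(1-|w|^2)w .
\]
By assumption, the three functions
\[
e_1=\sum_n nm(nm+2)|w_n|^2,\quad e_2=\sum_n(k^2n^2-\omega n)|w_n|^2,\quad e_3=\tfrac12\big[(1-|w|^2)^2\big]
\]
are nonnegative. Let $H=\big[|r\rho^2w_r|^2\big]-\rho^4e_1-r^2\rho^4e_2-r^2\rho^6e_3$. We multiply the equation by $2r^2\rho^2\overline{w_r}$ and average the real part, which gives
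\[
H'=-(\rho^4)'e_1-(r^2\rho^4)'e_2-(r^2\rho^6)'e_3\le0 .
\]
Since $W,W_r,W_s$ are bounded near the axis, $H=O(r^2)$ at zero. Since $\psi-V$ is bounded and in $H^1$, we have $\int_1^\infty|H|\dd r/r<\infty$. Hence $H\equiv0$. It follows that $e_1=e_2=e_3=0$, and then that $w_r=0$. As $w\to1$ at infinity, $w=1$.
\end{proof}

This proves Theorem \ref{thmnl}(ii). It also shows that $V$ is the only wave independent of $z$.

\subsection{The variational setting}
From now on, integrals and $L^p$ norms refer to the measure $r\dd r\dd s/2\pi$. Let $X$ be the Hilbert space of functions $\phi=\sum_n\phi_n(r)e^{ins}$, with $\phi_n$ real, such that
\[
\|\phi\|_X^2=\mathcal D(\phi)+\|\phi_s\|^2+\|\phi\|^2<\infty,\qquad\mathcal D(\phi)=\int|\phi_r|^2+\frac{|(m\mathsf N+1)\phi|^2}{r^2}.
\]
The map $\phi\mapsto e^{i\theta}\phi(r,m\theta+kz)$ identifies $X$ with the subspace of $H^1(\R^2\times\R/\frac{2\pi}k\mathbb Z)$ fixed by the isometries
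\[
\Phi\mapsto e^{-i\vartheta}\Phi(r,\theta+\vartheta,z-m\vartheta/k),\qquad\Phi\mapsto\overline{\Phi(r,-\theta,-z)}.
\]
In particular $X\subset L^3\cap L^4$, with locally compact embedding.

Let $\mathsf m(r)=[|\phi(r,\cdot)|^2]^{1/2}$. Integrating $(\mathsf m^2)'$ from $R$ to infinity gives the Strauss inequality
\begin{equation}\label{strauss}
R\,\mathsf m(R)^2\le2\|\phi\|_{L^2(r>R)}\|\phi_r\| .
\end{equation}
The Sobolev inequality on the circle gives
\begin{equation}\label{circle}
[|\phi|^p]\le C\,\mathsf m^{p-2}\,[|\phi|^2+|\phi_s|^2],\qquad p=3,4 .
\end{equation}
These two estimates control the tails, so the embedding $X\subset L^3\cap L^4$ is compact.

The action is $I(\phi)=T(\phi)+F(\rho+\phi)-F(\rho)$, where
\[
T(\phi)=\tfrac12\mathcal D(\phi)+\int q\rho\,\phi_0,\qquad
F(W)=\tfrac12\langle(k^2\mathsf N^2-\omega\mathsf N)W,W\rangle+\tfrac14\int(1-|W|^2)^2 .
\]
After expansion,
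\begin{equation}\label{I}
I(\phi)=\tfrac12Q(\phi)+\int\rho\,|\phi|^2\operatorname{Re}\phi+\tfrac14\int|\phi|^4,
\end{equation}
where, with $U_n=(\phi_n,-\phi_{-n})^\top$,
\begin{equation}\label{Q}
Q(\phi)=\langle(D_1-q+2\rho^2)\phi_0,\phi_0\rangle+\sum_{n\ge1}\langle(L_{nm}+n^2k^2-n\omega\sigma_3)U_n,U_n\rangle .
\end{equation}
Thus $I$ is smooth on $X$. The above isometries preserve $V$ and the equation. By symmetric criticality, each critical point of $I$ therefore gives a wave $W=\rho+\phi$ of type $(m,k,\omega)$.

\begin{lem}[Mountain pass geometry]\label{lemgeom}
If $k^2<\omega<\omega_m^*(k)$, then $Q\ge c_Q\|\cdot\|_X^2$ for some $c_Q>0$, and $I$ takes negative values.
\end{lem}

\begin{proof}
The first operator in \eqref{Q} is at least $2\rho^2$ and has essential spectrum $[2,\infty)$, so it is bounded below by a positive constant. With $\vartheta=\omega/\omega_m^*(k)<1$, Lemma \ref{lemcount} gives
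\[
L_{nm}+n^2k^2-n\omega\sigma_3\ge(1-\vartheta)(L_{nm}+n^2k^2)\ge(1-\vartheta)k^2 .
\]
Hence $Q(\phi)\ge c\|\phi\|^2$. We also have $Q(\phi)\ge\mathcal D(\phi)+\frac{k^2}2\|\phi_s\|^2-C\|\phi\|^2$, and the two bounds together give coercivity.

Next, let $\phi=\chi(r)(e^{is}-\rho)$, where $\chi=1$ on $[2,R]$, $\chi=0$ outside $[1,R+1]$, and $\chi$ is affine in between. Then $I(\phi)=\frac14(k^2-\omega)R^2+O(R)$, which is negative for large $R$.
\end{proof}

\subsection{Proof of Theorem \ref{thmnl}(i)}
Fix $\phi^*$ with $I(\phi^*)<0$. Let $\ell$ be the infimum of $\max I$ over the paths from $0$ to $\phi^*$. By Lemma \ref{lemgeom} and \eqref{I}, $\ell>0$.

\step{Step 1: a Palais--Smale sequence on which $T$ is bounded.} We add the scaling parameter as a variable, following Jeanjean \cite{Jea} and Hirata, Ikoma and Tanaka \cite{HIT}. Set
\[
\mathcal S_\sigma\phi=(\rho+\phi)(e^{-\sigma}r,s)-\rho(r).
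\]
This defines a continuous map from $\R\times X$ to $X$. Let $\mathsf e(W)$ be the integrand of $\mathcal D(W)$. By \eqref{profile},
\[
T(\phi)=\lim_{R\to\infty}\frac12\int_{r<R}\big(\mathsf e(\rho+\phi)-\mathsf e(\rho)\big).
\]
The Dirichlet integral is scale invariant, and $\int_{r<R}\mathsf e(\rho)=\log R+c_0+o(1)$. Hence $T(\mathcal S_\sigma\phi)=T(\phi)-\sigma/2$, and
\[
\widetilde I(\sigma,\phi):=I(\mathcal S_\sigma\phi)=T(\phi)-\frac\sigma2+e^{2\sigma}F(\rho+\phi)-F(\rho)
\]
is of class $C^1$. Its mountain pass level between $(0,0)$ and $(0,\phi^*)$ is again $\ell$.

We use the quantitative minimax principle \cite[Theorem 2.8]{Wil}. It states that, for small $\epsilon$, within distance $2\sqrt\epsilon$ of any admissible path on which $\widetilde I\le\ell+\epsilon$, there is a point where $|\widetilde I-\ell|\le2\epsilon$ and $\|\widetilde I'\|\le8\sqrt\epsilon$. Applied to paths in $\{\sigma=0\}$, it provides a Palais--Smale sequence $(\sigma_j,\widetilde\phi^j)$ with $\sigma_j\to0$. The functions $\phi^j=\mathcal S_{\sigma_j}\widetilde\phi^j$ satisfy
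\[
I(\phi^j)\to\ell,\qquad I'(\phi^j)\to0,\qquad F(\rho+\phi^j)\to\tfrac14,
\]
the last limit coming from $\partial_\sigma\widetilde I\to0$. In particular, $T(\phi^j)$ is bounded. In the next two steps we write $\phi=\phi^j$, and constants are independent of $j$.

\step{Step 2: a logarithmic bound.} Since $q\le C(1+r)^{-2}$, the Cauchy--Schwarz inequality gives, for $A\ge2$,
\[
\Big|\int q\rho\,\phi_0\Big|\le C\sqrt{\log A}\,\|\phi_0/r\|+CA^{-1}\|\phi\| .
\]
Here the two terms come from $r<A$ and $r>A$. We take $A=2+\|\phi\|$ and use the bound on $T(\phi)$ to obtain
\begin{equation}\label{log}
\mathcal D(\phi)\le C\log(2+\|\phi\|).
\end{equation}

\step{Step 3: the sequence is bounded.} Fix $\delta>0$ such that $3C\delta\le c_Q/2$, with $C$ from \eqref{circle}. Let $R\ge1$ be the smallest number such that $\mathsf m\le\delta$ on $[R,\infty)$; it exists by \eqref{strauss}.

We first test $I'(\phi)$ against $\phi$. On $r<R$ we use $3|\phi|^3-|\phi|^4\le C$, and on $r>R$ we use \eqref{circle}. This gives
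\[
c_Q\|\phi\|_X^2\le C\|\phi\|_X+CR^2+\tfrac12c_Q\|\phi\|_X^2,\qquad\text{hence}\qquad\|\phi\|_X\le CR .
\]
We next test against $\chi^2\phi$, where $\chi=\min((r-R)_+,1)$. The quadratic part equals $Q(\chi\phi)-\int\chi'^2|\phi|^2$. The quartic part is nonnegative, and the cubic part is at most $\frac12c_Q\|\chi\phi\|_X^2$ in absolute value. Since $\int_{R<r<R+1}|\phi|^2\le2\delta^2R$, we obtain
\[
\tfrac12c_Q\|\chi\phi\|_X^2\le C\|\chi\phi\|_X+2\delta^2R,\qquad\text{hence}\qquad\|\phi\|^2_{L^2(r>R)}\le CR .
\]
If $R>1$, then $\mathsf m(R)=\delta$, and \eqref{strauss} yields $\delta^2R\le C\sqrt{R\,\mathcal D(\phi)}$. Together with \eqref{log}, this gives
\[
R\le C\,\mathcal D(\phi)\le C\log(2+CR).
\]
Therefore $R$ is bounded, and so is $\|\phi\|_X$.

\step{Step 4: conclusion.} A subsequence of $(\phi^j)$ converges weakly in $X$ and strongly in $L^3\cap L^4$. The nonlinear terms of $I'(\phi^j)$ then converge in $X^*$. Since $Q$ is coercive, the subsequence converges strongly in $X$. Its limit is a critical point at level $\ell>0$, so it is nonzero. By Lemma \ref{lemrigid}, the corresponding wave depends on $z$. \qed

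\subsection{Proof of Theorem \ref{thmnl}(iii)}
Let $m=-1$ and $\omega=\omega_{-1,0}(k)$, and let $(u,v)$ be a real eigenfunction. It minimizes the nonnegative form of $L_{-1}+k^2-\omega\sigma_3$. The off-diagonal entries are negative, so $(|u|,|v|)$ is also a minimizer, and by simplicity we may take $u,v\ge0$. Then $(-\Delta+C)u\ge0$ in $\R^2$, and $u(0)>0$ by the strong maximum principle. We normalize $u(0)=\rho'(0)$.

By Lemma \ref{lemharm} and the proof of Lemma \ref{lemgeom}, $Q$ is coercive on $\{U_1=0\}$. By Theorem \ref{thmspec}(i), the operator $I''(0):X\to X^*$ is thus Fredholm of index zero, with kernel spanned by $\varphi=ue^{is}-ve^{-is}$. Moreover,
\[
\partial_\omega Q(\varphi)=\|v\|^2-\|u\|^2\ne0
\]
by \eqref{krein}. These are the hypotheses of the Crandall--Rabinowitz theorem \cite{CR}. It gives a smooth curve $(\omega(\varepsilon),\phi^\varepsilon)$ of critical points, with $\phi^\varepsilon=\varepsilon\varphi+O(\varepsilon^2)$ in $X$. By elliptic regularity,
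\[
\psi_\varepsilon(0)=\rho e^{i\theta}+\varepsilon ue^{ikz}-\varepsilon ve^{i(2\theta-kz)}+O(\varepsilon^2)\qquad\text{in }C^1(\R^3).
\]
In each horizontal plane, $V$ has a single zero, which is nondegenerate, and $|V|\to1$ at infinity. For small $\varepsilon$, $\psi_\varepsilon(0)$ therefore has a single zero in that plane. As $v(0)=0$, it lies at $re^{i\theta}=-\varepsilon e^{ikz}+O(\varepsilon^2)$. Since $|\psi_\varepsilon(0)|$ depends only on $r$ and $kz-\theta$, these zeros form a helix. \qed

\appendix
\section{Explicit inequalities}\label{app}

Throughout, $y=x/(x+6)\in(0,1)$, so that $x=6y/(1-y)$ and $y_\xi=2y(1-y)$. We set $\bar h=y(6-5y)$ and note that $x(\bar h-1)=6y(5y-1)$.

\subsection{Proof of Lemma \ref{lembound}}
Define $\varrho>0$ by
\[
\varrho^2=\frac{x(x+11)}{(x+6)^2}=\frac{y(11-5y)}6 .
\]
Then $x(1-\varrho^2)=\bar h$, and $\eta:=\varrho_\xi/\varrho=(1-y)(11-10y)/(11-5y)$. A computation gives
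\[
\frac{\varrho_{\xi\xi}}\varrho-1+\bar h=\eta_\xi+\eta^2-1+\bar h=\frac{y(1-y)(22+185y-75y^2)}{(11-5y)^2}\ge0 .
\]
Thus $\varrho$ is a subsolution of \eqref{profile}. The quotient $w=\varrho/\rho$ is $C^1$ on $[0,\infty)$, tends to $1$ at infinity, and satisfies
\[
(r\rho^2w')'\ge r\rho^4w(w^2-1).
\]
On a component of $\{w>1\}$, the function $r\rho^2w'$ would be strictly increasing, and nonnegative at the left endpoint. Then $w$ would increase on that component, which contradicts $w(\infty)=1$. Hence $\varrho\le\rho$, that is, $h\le\bar h$. \qed

\subsection{Proof of Lemma \ref{lemcomp}}
For fixed $x$, the matrix $M+\operatorname{diag}(Y,0)$ is affine in $h$. It is nonnegative at $h=0$, because $(m+1)^2+Y\ge0$. It therefore suffices to treat $h=\bar h$. Then $M_{22}>0$, and we must show that $-\det M\le YM_{22}$, where
\[
-\det M=\bar h^2-\big((m+1)^2-2\bar h\big)\big((m-1)^2-2\bar h\big)+6\mu y(5y-1)-\frac{p_m}\tau x .
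\]
We set
\[
d=(1-y)M_{22}=(m-1)^2(1-y)+(6\tau-12)y+22y^2-10y^3 .
\]
Bounding convex functions by their tangents at $y=1$ and $y=0$ respectively, we get
\[
\frac{Z_{11/2}}{y(1-y)}=\frac{1056}{(11+y)^2}\ge\frac{11}9(7-y)\ge8.4-1.2y,\qquad
\frac{Z_5}{y(1-y)}=\frac{240}{(5+y)^2}\ge9.6-4y .
\]
All decimals are exact rational numbers.

\step{Case (a).} Here $p_m=0$, $\mu=2(\sqrt5-1)\in(2.47,2.48)$ and $6\tau>9.7$. Thus $d\ge4-6.3y+22y^2-10y^3$ and
\[
-\frac{\det M}y=48-6\mu+(30\mu-148)y+180y^2-75y^3\le33.2-73y+180y^2-75y^3 .
\]
It follows that
\begin{align*}
(8.4-1.2y)d+\frac{\det M}y&\ge0.4+15.28y+12.36y^2-35.4y^3+12y^4\\
&\ge3y(5-4y^2)+12y^2(1-y)^2\ge0 .
\end{align*}

\step{Case (b).} Here $p_m=0$, $\mu=(32\sqrt2-2)/7\in(6.17,6.18)$ and $6\tau>22.9$. Thus $d\ge9+1.9y+22y^2-10y^3$ and
\begin{align*}
-\det M&=-9+(120-6\mu)y+(30\mu-208)y^2+180y^3-75y^4\\
&\le-9+83y-22y^2+180y^3-75y^4 .
\end{align*}
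Since $Z_{11/2}\ge7y(1-y)$, we conclude from
\[
7yd+\det M\ge(9-20y+14y^2)+y^2(1-y)(21-5y)>0 .
\]

\step{Case (c).} We must show that $M_{22}-\det M\le Z_5M_{22}$. Here $6\mu=\frac{254}{13}$, $p_m/\tau-\tau=\frac{35}{39}$ and $d=9-8y+22y^2-10y^3$. Using $(1-y)^{-1}\ge1+y+y^2+y^3+y^4$, we find
\begin{align*}
\frac{M_{22}-\det M}y&=108-198y+180y^2-75y^3+\frac{254}{13}(5y-1)-\frac{70}{13(1-y)}\\
&\le84-105y+175y^2-80y^3-5y^4 .
\end{align*}
Subtracting this polynomial from $(9.6-4y)d$ leaves
\[
(2.4-7.8y+7y^2)+y^2(61.2-104y+45y^2).
\]
Both quadratics have negative discriminant, so this is positive. \qed

\end{document}
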